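\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\hd}{\hat d}
\newcommand{\hB}{\hat B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\let\phi\varphi

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Topological estimates using critical integral curvature bounds]{Topological estimates for noncollapsed manifolds using critical integral lower curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete noncollapsed Riemannian $n$-manifold is homotopy dominated by a CW complex with at most $C(1+\int\sec_-^{n/2})$ cells, where $\sec_-$ is the negative part of the sectional curvature and $C$ depends only on $n$ and the noncollapsing constant. This bounds the Betti numbers over every field, the size of a presentation of the fundamental group, and the number of ends. The curvature integral need not be small, and no upper curvature bound or pointwise Ricci bound is assumed. The exponent and the linear growth are optimal.
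\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Given a Riemannian manifold $M^n$, let $\kappa(x)\geq0$ be the negative part of the smallest sectional curvature at $x$. We call
$$E(M)=\int_M\kappa^{n/2}\,d\vol$$
the \emph{energy} of $M$. It is scale invariant, and it vanishes exactly when $\sec\geq0$. The theorems of Gauss--Bonnet and Huber \cite{Hu} bound the topology of a complete surface linearly by its energy. In this paper we prove such a bound in all dimensions, for manifolds which are not collapsed (Theorem \ref{thm:main}).

Under a pointwise lower bound on sectional curvature, the basic results of this kind are Gromov's Betti number estimate \cite{Gr} and the finiteness theorems of Grove--Petersen and Grove--Petersen--Wu \cite{GP,GPW}. Abresch \cite{Ab} extended the former to open manifolds of asymptotically nonnegative curvature. All of these rest on triangle comparison.

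Comparison geometry with integral bounds has instead relied on volume estimates. Gallot \cite{Ga} and Petersen--Wei \cite{PW} obtained them from $L^p$ bounds on the negative part of the Ricci curvature with $p>n/2$. Petersen--Shteingold--Wei \cite{PSW} estimated tubes around geodesics, and used this to extend the Grove--Petersen theorem to integral sectional curvature bounds with $p>n-1$. Chahine \cite{Ch}, whose paper is our starting point, generalized their tube estimate to minimal submanifolds of any dimension. The exponents there again exceed $n/2$, and the geometric applications need the integral to be small.

At the scale-invariant exponent $n/2$, the general topological estimates we know of require control of more of the curvature tensor. Anderson--Cheeger \cite{AC} and Jiang--Wei \cite{JW} prove diffeomorphism finiteness for noncollapsed manifolds from a bound on $\int|Rm|^{n/2}$ and a pointwise Ricci bound. B\'erard--Besson \cite{BB} estimate real Betti numbers by the Bochner technique. This involves the negative part of the curvature operator, which $\kappa$ does not control when $n\geq4$.

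We say that $M$ is \emph{$v$-noncollapsed up to scale $r_0$} if $\vol B(x,r)\geq vr^n$ for all $x\in M$ and $0<r\leq r_0$. A CW complex \emph{dominates} $M$ if the identity of $M$ factors through it up to homotopy. Let $c(M)$ be the least number of cells in such a complex. Our main result is

\begin{theorem}\label{thm:main}
For $n\geq3$ and $v>0$ there is a constant $C=C(n,v)$ such that the following holds for every complete connected Riemannian manifold $M^n$.
\begin{enumerate}
\item If $M$ is closed and $v$-noncollapsed up to scale $\diam M$, then
$$c(M)\leq C\Big(1+\int_M\kappa^{n/2}\Big).$$
\item If $M$ is closed and $v$-noncollapsed up to scale $r_0$, then
$$c(M)\leq C\int_M\big(r_0^{-n}+\kappa^{n/2}\big).$$
\item If $M$ is open and $v$-noncollapsed at all scales, then
$$c(M)\leq1+C\int_M\kappa^{n/2}.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:betti}
In each case the right hand side bounds $\sum_jb_j(M;\mathbb F)$ for every field $\mathbb F$, the number of ends of $M$, and the numbers of generators and of relations in some presentation of $\pi_1(M)$.
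\end{corollary}

Part (3) is an analogue of Huber's theorem: an open noncollapsed manifold of finite energy is finitely dominated. It is contractible if $E(M)<1/C$. By the Bishop--Gromov inequality, part (1) applies to manifolds with $Ric\geq-(n-1)$, volume bounded below and diameter bounded above.

\begin{remark}
The linear growth and the exponent are optimal. Fix a metric on $\mathbb R^n\#(S^1\times S^{n-1})$ which is Euclidean outside a compact set, scale it by a small $\delta$, and insert $k$ well separated copies into $\mathbb R^n$ or a flat torus. The noncollapsing constant is independent of $k$ and $\delta$, while $b_1\geq k$ and $\int\kappa^p=c_pk\delta^{n-2p}$.
\end{remark}

\begin{remark}
Noncollapsing cannot be omitted, since the product of any closed manifold with a short circle has arbitrarily small energy and volume. Nor can sectional curvature be replaced by Ricci curvature, by the four-dimensional examples of Perelman \cite{Pe2} and Menguy \cite{Me}.
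\end{remark}

The local part of the proof also extends the Grove--Petersen--Wu theorem to the critical exponent.

\begin{corollary}\label{cor:finite}
There is $\epsilon=\epsilon(n,v)>0$ with the following property. For any $r_0,\Lambda>0$, the closed $n$-manifolds which are $v$-noncollapsed up to scale $r_0$ and satisfy
$$\vol M\leq\Lambda,\qquad\sup_x\int_{B(x,r_0)}\kappa^{n/2}\leq\epsilon$$
have finitely many homotopy types, and finitely many homeomorphism types if $n\geq4$.
\end{corollary}

\begin{remark}
We do not claim finiteness of homotopy types when the energy is merely bounded, because the proof does not control the twisting of long necks. Our constants come from compactness arguments and are not explicit.
\end{remark}

The difficulty at the critical exponent is that errors do not sum over scales. Changing the opening of a rotationally symmetric cone by a fixed amount over $T$ dyadic scales costs energy $O(T^{1-n/2})$. Thus neither comparison angles nor volume ratios are almost monotone. Moreover, positive curvature costs no energy, so the regions between concentration scales need not be close to flat cones, as they are in \cite{AC,JW}, or to cones at all.

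We first show that a noncollapsed ball of small energy is close to an Alexandrov space at each scale separately. This uses a conformal change to a weighted manifold with a lower Ricci bound, an idea used for Kato bounds by Carron--Mondello--Tewodrose \cite{CMT}, and the obstacle decomposition used by Ouyang--Spector--Stockdale \cite{OSS}. We then rescale $M$ at each point by the radius at which energy concentrates. The main step, Theorem \ref{thm:count}, says that outside a collection of necks the rescaled manifold has size linear in the energy. We prove it by applying the mass transport principle \cite{BS,AL} to a random limit, which is an incomplete space of locally nonnegative curvature. Finally, we deform each neck into a bounded neighborhood of one of its ends.

Section \ref{sec:prelim} collects facts about Alexandrov spaces and local contractibility. Section \ref{sec:small} treats balls of small energy. The limit spaces are studied in Section \ref{sec:limits} and the necks in Section \ref{sec:necks}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:top}.

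\section{Preliminaries}\label{sec:prelim}

Fix $n\geq3$ and $v>0$. Constants $C$ depend only on $n$ and $v$ unless otherwise indicated, and $\omega_n$ is the volume of the Euclidean unit ball. We pass to subsequences without comment.

\subsection{Alexandrov spaces}
We use the basic theory in \cite{BGP,BBI}. A length space is \emph{locally nonnegatively curved} if every point has a neighborhood in which the quadruple comparison
\begin{equation}\label{eq:quad}
\tilde\angle x_1zx_2+\tilde\angle x_2zx_3+\tilde\angle x_3zx_1\leq2\pi
\end{equation}
holds for Euclidean comparison angles. If the space is complete, then \eqref{eq:quad} holds globally. Let $\cX$ be the class of complete $n$-dimensional nonnegatively curved spaces with $\cH^n(B(x,r))\geq800^{-n}vr^n$ for all $x$ and $r$. It is scale invariant and compact in the pointed Gromov--Hausdorff topology. We need three further facts.

\smallskip
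(A1) Let $p\neq q$ be joined by a shortest path in a locally compact, locally nonnegatively curved length space, which need not be complete. If $\alpha$ is a unit speed shortest path from $q$ making angle $\vartheta$ with it, then
$$d(p,\alpha(t))^2\leq d(p,q)^2-2t\,d(p,q)\cos\vartheta+t^2+o(t^2).$$
This is the inequality proved in \cite[Section 3]{Pt2}. The space there is geodesic, but the proof uses only shortest paths between points near a given one. Those it needs exist here by local compactness and nonbranching.

\smallskip
(A2) In a finite-dimensional Alexandrov space, small balls about a point $o$ are homeomorphic to the open cone over the space of directions $\Sigma_o$. A proper distance function without critical points is a locally trivial fibration \cite{Pe1,Ka}.

\smallskip
(A3) There is $L=L(n,v)$ such that every ball $B(x,r)$ in a space of $\cX$ is contractible in $B(x,Lr)$. Indeed, each point has small neighborhoods which are superlevel sets of a strictly concave function, hence contractible, and these lift to nearby spaces of the same dimension \cite[4.3]{PP}, \cite[Section 7]{Pt1}. Compactness and scaling give $L$. In particular the spaces in $\cX$ are contractible.

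\begin{lemma}\label{lem:retract}
Let $o\in X\in\cX$ and $\delta>0$. The identity of $Y=X\setminus\{o\}$ is homotopic, relative to a punctured neighborhood of $o$, to a map into $Y\cap B(o,\delta)$.
\end{lemma}

\begin{proof}
Suppose first that $\Sigma_o$ contains points $\xi,\xi'$ more than $\pi/2$ apart. Its universal cover has curvature $\geq1$ and dimension at least two. On the cover, the distance from the preimage of $\xi$ has maximum greater than $\pi/2$, so by comparison it has a unique maximum point. The deck group fixes this point, hence $\Sigma_o$ is simply connected. Let $K$ be a small closed conical neighborhood of $o$. Since $X$ is contractible, van Kampen's theorem gives $\pi_1(Y)=1$ and excision gives $H_*(Y,K\setminus\{o\})=0$. Thus $K\setminus\{o\}$ is a strong deformation retract of $Y$.

Now suppose $\diam\Sigma_o\leq\pi/2$. By (A2) it suffices to show that $d(o,\cdot)$ has no critical point $x\neq o$. We argue as in \cite{GP}. If $x$ is critical, $z$ is any point and $\vartheta$ is the angle at $o$ between shortest paths to $x$ and $z$, then
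$$|oz|^2-|ox|^2\leq|xz|^2\leq|oz|^2+|ox|^2-2|oz||ox|\cos\vartheta.$$
Hence $0\leq\cos\vartheta\leq|ox|/|oz|$. The directions to distant points therefore accumulate on a metric sphere in $\Sigma_o$, which has measure zero. The logarithm at $o$ does not decrease distances, so $\cH^n(B(o,r))=o(r^n)$, a contradiction.
\end{proof}

\subsection{Local contractibility}
A metric space is \emph{$(s,\lambda)$-contractible} on a subset $A$ if $B(x,r)$ is contractible in $B(x,\lambda r)$ for $x\in A$ and $r\leq s$. In such a space, maps and homotopies can be extended over small simplices by induction on skeleta, with diameters growing by a bounded factor at each step. Applied to nerves of fine covers, this gives the following pointed form of a result of Petersen \cite{P}.

\begin{lemma}\label{lem:transfer}
Let $Z_i$ be $n$-manifolds with proper metrics, converging in the pointed Gromov--Hausdorff sense to an $n$-dimensional proper space $Z$. Suppose that for each $r$ there are $s,\lambda$ such that $Z$ and all but finitely many $Z_i$ are $(s,\lambda)$-contractible on the $r$-ball about the base point. Then on any fixed ball the approximations can be taken to be continuous maps $\phi_i$ into $Z$ and $\psi_i$ into $Z_i$. Moreover, $\psi_i\phi_i$ is homotopic to the inclusion with tracks of diameter $o(1)$.
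\end{lemma}

\section{Comparison on balls of small energy}\label{sec:small}

Call a ball $B(x,r)$ in a complete $n$-manifold \emph{regular} if
$$\vol B(x,r)\leq2\omega_nr^n\quad\text{and}\quad\inf_c\int_{B(x,r)}|\phi-c|^2\leq C_Pr^2\int_{B(x,3r)}|\nabla\phi|^2$$
for all Lipschitz $\phi$. The constant $C_P=C_P(n)$ is fixed in Step 4 below. We take it large enough that all sufficiently small balls centered in a compact set are regular. The next proposition propagates regularity to a larger scale with no loss in the constants.

\begin{proposition}\label{prop:key}
Let $(M_i,p_i)$ be complete $n$-manifolds with $\int_{B(p_i,20)}\kappa^{n/2}\to0$. Suppose that every ball of radius $r\leq1/4$ centered in $B(p_i,20)$ is regular and has volume at least $vr^n$. Then $B(p_i,1)$ is regular for large $i$, and \eqref{eq:quad} holds in every Gromov--Hausdorff limit of these balls.
\end{proposition}

\begin{proof}
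We omit the index $i$. Choose a smooth domain $B(p,15)\subset\Omega\subset B(p,16)$. By covering, $\vol(\Omega\cap B(x,r))\leq Cr^n$ for all $x\in\Omega$ and $r>0$. The volume bounds and Poincar\'e inequalities imply the Sobolev and Morrey inequalities \cite[Theorem 5.1]{HK}
\begin{align}
\norm\phi_{2n/(n-2)}^2&\leq C\int_\Omega\big(|\nabla\phi|^2+\phi^2\big),&&\phi\in H^1_0(\Omega),\label{eq:sob}\\
|\phi(x)-\phi(y)|&\leq Cd(x,y)^{3/4}\norm{\nabla\phi}_{L^{4n}(\Omega)},&&x,y\in B(p,10).\label{eq:morrey}
\end{align}
By \eqref{eq:sob} and the resulting Gaussian heat kernel bound \cite{Da}, the Dirichlet Green function of $1-\Delta$ on $\Omega$ is at most $Cd(x,y)^{2-n}$.

\emph{Step 1: a conformal change.} Choose a smooth function $K>2n^2\kappa$ on $\overline\Omega$ with $\norm K_{n/2}\to0$. For large $i$ the operator $1-\Delta-K$ is coercive by \eqref{eq:sob}. Hence there is a smooth $w\geq0$ with
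$$(1-\Delta)w=K(1+w)=:F,\qquad w|_{\partial\Omega}=0.$$
Testing with $w^{2a-1}$ for $a\geq1$ gives
$$\frac1a\int\big(|\nabla w^a|^2+w^{2a}\big)\leq\norm K_1+2\norm K_{n/2}\norm{w^a}_{2n/(n-2)}^2.$$
Thus $\norm{\nabla w}_2\to0$ and $\norm w_s\to0$ for every $s<\infty$. In particular $\norm F_q\to0$ for $q=\frac n2-\frac14\geq\frac54$.

Extend $w$ by zero and put $f=\frac1{2n}\log(1+w)$, $\bar g=e^{2f}g$ and $\bar m=e^{2f}\vol$. Then $\bar d\geq d$ and $\vol\leq\bar m\leq\vol_{\bar g}$. Since $\bar m=e^{-(n-2)f}\vol_{\bar g}$, the Bakry--\'Emery tensor of $(\Omega,\bar g,\bar m)$ with dimension parameter $2n-2$ is
\begin{equation}\label{eq:BE}
Ric-(\Delta f)g-2(n-2)\,df\otimes df\ \geq\ Ric-\frac{\Delta w}{2n(1+w)}\,g\ \geq\ -\bar g.
\end{equation}

\emph{Step 2: distances.} We claim that
\begin{equation}\label{eq:dist}
d\leq\bar d\leq d+o(1)\quad\text{on }B(p,4).
\end{equation}
Applying \eqref{eq:morrey} to $\bar d(x,\cdot)$ gives $\bar d\leq Cd^{3/4}$ on $B(p,10)$. Put $\eta=\norm F_q^{q/2}$ and extend $F$ by zero. Let $Z$ be the set of $x\in\Omega$ such that $\int_{B(x,r)}F^q>\eta r^{3/4}$ for some $r$. By Vitali's lemma, $Z$ is covered by balls whose radii satisfy $\sum r_j^{3/4}\leq C\eta$. For $x\notin Z$, the Green function bound and H\"older's inequality give
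$$w(x)\leq C\sum_rr^{2-n/q}(\eta r^{3/4})^{1/q}=C\eta^{1/q}\sum_rr^{1/(4q)}\leq C_0\eta^{1/q},$$
where the sums run over dyadic $r\leq64$. So finitely many of the balls cover the compact set $\{w\geq2C_0\eta^{1/q}\}$. Follow a minimizing $g$-geodesic between two points of $B(p,4)$. Whenever it meets the closure of one of these balls, jump to its last point in that closure. Each ball is used at most once, so the jumps have total $\bar d$-length at most $C\sum r_j^{3/4}=o(1)$. On the remaining arcs $w=o(1)$. This proves \eqref{eq:dist}.

\emph{Step 3: curvature.} Let $\bar\kappa$ be the negative part of the least sectional curvature of $\bar g$. We claim that
\begin{equation}\label{eq:L1}
\int_{B(p,10)}\bar\kappa\,d\bar m\to0.
\end{equation}
Since $e^{2f}\bar\kappa\leq\kappa+C(|\nabla^2w|+|\nabla w|^2)$, it suffices to estimate $\nabla^2w$ in $L^1$. For $\lambda>0$ let $b\in H^1_0(\Omega)\cap W^{2,2}(\Omega)$ solve the obstacle problem \cite[Chapter IV]{KS}
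$$b\geq0,\qquad(1-\Delta)b\geq F-\lambda,\quad\text{with equality on }O=\{b>0\}.$$
Almost everywhere off $O$ we have $\nabla^2b=0$, and hence $F\leq\lambda$. The outward normal derivative of $b$ is nonpositive, so $0\leq\int_\Omega(1-\Delta)b=\int_O(F-\lambda)$. With $J=\int F^{5/4}$, H\"older's inequality gives $\vol O\leq\lambda^{-5/4}J$.

Put $\zeta=w-b$. Then $(1-\Delta)\zeta$ equals $\lambda$ on $O$ and $F$ elsewhere, so
$$\norm{\nabla\zeta}_2^2+\norm{\Delta\zeta}_2^2\leq C\norm{(1-\Delta)\zeta}_2^2\leq C\lambda^{3/4}J.$$
Let $\chi$ be a $1$-Lipschitz cutoff supported in $\Omega$ and equal to $1$ on $B(p,10)$. The integrated Bochner formula gives
$$\int\chi^2|\nabla^2\zeta|^2\leq C\int\big((\Delta\zeta)^2+|\nabla\zeta|^2\big)+C\norm K_{n/2}\norm{\chi|\nabla\zeta|}^2_{2n/(n-2)}.$$
The last term can be absorbed using \eqref{eq:sob}. Since $\nabla^2w=\nabla^2\zeta$ almost everywhere off $O$, Chebyshev's inequality yields
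$$\vol\big(B(p,10)\cap\{|\nabla^2w|>\lambda\}\big)\leq C\lambda^{-5/4}J.$$
As $J\to0$ and $\vol\Omega\leq C$, integration in $\lambda$ proves \eqref{eq:L1}.

\emph{Step 4: regularity.} Let $\bar B_r$ be the $\bar d$-ball about $p$. For $\phi\geq0$ let $\cF_\phi(x,y)$ be the infimum of $\int_\gamma\phi$ over minimizing $\bar g$-geodesics from $x$ to $y$. By \eqref{eq:BE} and weighted volume comparison \cite{WW}, the segment inequality of \cite{CC} holds for $r\leq4$:
\begin{equation}\label{eq:seg}
\iint_{\bar B_r\times\bar B_r}\cF_\phi\,d\bar m\,d\bar m\leq C(n)\,\bar m(\bar B_r)\int_{\bar B_{2r}}\phi\,d\bar m.
\end{equation}
Apply it to $|\bar\nabla\phi|^2$ with $r=3/2$. We have $B(p,1)\subset\bar B_{3/2}$, $\bar B_3\subset B(p,3)$ and $|\bar\nabla\phi|^2\bar m=|\nabla\phi|^2\vol$. This gives the Poincar\'e inequality on $B(p,1)$ with a constant depending only on $n$, and in particular not on the constant in the hypothesis. We take $C_P$ at least this large.

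The index form of linearly growing fields along a minimizing geodesic gives, in the barrier sense,
\begin{equation}\label{eq:hess}
\bar\nabla^2\tfrac12\bar d(x,\cdot)^2\leq\big(1+\bar d(x,y)\cF_{\bar\kappa}(x,y)\big)\bar g\quad\text{at }y.
\end{equation}
Fix a small $\delta>0$. Since $\bar m(B(p,\delta))\geq v\delta^n$, \eqref{eq:L1} and \eqref{eq:seg} provide $x\in B(p,\delta)$ such that $\cF_{\bar\kappa}(x,y)\leq\delta$ for all $y\in B(p,1)$ outside a set of volume $o(1)$. Along the geodesics to these points, \eqref{eq:hess} bounds the polar volume density of $\bar g$ by $t^{n-1}e^{(n-1)\delta t}$. Hence
$$\vol B(p,1)\leq\omega_n(1+2\delta)^ne^{2n\delta}+o(1),$$
and $B(p,1)$ is regular.

\emph{Step 5: quadruples.} For generic $z,x,y\in\bar B_2$ let $\xi_x,\xi_y\in T_zM$ be the $\bar g$-logarithms of $x$ and $y$. Integrating \eqref{eq:hess} for $\bar d(y,\cdot)$ along the geodesic $\gamma$ from $z$ to $x$ gives
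$$\bar d(x,y)^2\leq|\xi_x-\xi_y|^2+C\int_\gamma\cF_{\bar\kappa}(y,\cdot).$$
By \eqref{eq:L1} and two applications of \eqref{eq:seg}, the error term tends to zero in $L^1$ as a function of $(z,x,y)$. Balls of a fixed radius have measure bounded below. So any $z,x_1,x_2,x_3\in B(p,1)$ can be moved by $o(1)$ to make all three error terms $o(1)$. The angles between three Euclidean vectors sum to at most $2\pi$. With \eqref{eq:dist}, this gives \eqref{eq:quad} in the limit.
\end{proof}

\begin{theorem}\label{thm:eps}
There are $\epsilon,\tau\in(0,1)$, depending only on $n$ and $v$, with the following property. Let $M^n$ be complete, let $\int_{B(p,s)}\kappa^{n/2}\leq\epsilon$, and suppose $\vol B(x,r)\geq vr^n$ whenever $r\leq s-d(p,x)$. Then $B(p,r)$ is regular for $r\leq s/100$, and is contractible in $B(p,3Lr)$ for $r\leq\tau s$.
\end{theorem}

\begin{proof}
Put $\sigma(x)=s-d(p,x)$. Suppose one of the two properties fails for $B(p,r)$. The infimum of $r'/\sigma(x)$, over the balls $B(x,r')$ with $x\in B(p,s)$ for which it fails, is positive. Choose such a ball whose ratio is at most $r/s$ and less than twice the infimum, and rescale so that $r'=1$. The property then holds for all balls of radius at most $1/4$ centered in $B(x,\sigma(x)/2)$.

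For regularity we have $\sigma(x)\geq100$, so a sequence of counterexamples with $\epsilon\to0$ contradicts Proposition \ref{prop:key}.

For contractibility take counterexamples with $\epsilon,\tau\to0$, so that $\sigma(x_i)\to\infty$. By the first part and Proposition \ref{prop:key} at every fixed scale, $(M_i,x_i)$ converges to a complete nonnegatively curved space $(X,x)$. The limit measure satisfies $vr^n\leq m(B(y,r))\leq2\omega_nr^n$, so $X$ has dimension $n$ and $m\leq2^{n+1}\cH^n$. Hence $X\in\cX$. By Lemma \ref{lem:transfer}, the inclusion of $B(x_i,1)$ is homotopic with short tracks to $\psi_i\phi_i$. The map $\phi_i$ lands in $B(x,2)$, which contracts in $B(x,2L)$. So $B(x_i,1)$ contracts in $B(x_i,3L)$, a contradiction.
\end{proof}

\section{The Whitney metric and its limits}\label{sec:limits}

\subsection{The Whitney metric}
Fix $\epsilon$ as in Theorem \ref{thm:eps}. Call a finite measure $\mu$ on a complete connected $n$-manifold \emph{admissible} if it has a continuous density which is at least $\kappa^{n/2}$, and
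$$\vol B(x,r)\geq vr^n\quad\text{whenever }\mu(B(x,r))<1.$$
From now on $M$ carries an admissible measure with $\mu(M)>\epsilon$. Put
$$\rho(x)=\sup\{r:\mu(B(x,r))\leq\epsilon\},\qquad h=\log\rho.$$
Then $\rho$ is positive, $1$-Lipschitz and proper, and $\mu(B(x,\rho(x)))=\epsilon$. The \emph{Whitney metric} $\hd$ is the length metric of $\rho^{-2}g$, and $\hB$ denotes its balls. It is complete, $h$ is $1$-Lipschitz for it, and
\begin{equation}\label{eq:whit}
\log\Big(1+\frac{d(x,y)}{\rho(x)}\Big)\leq\hd(x,y)\leq-\log\Big(1-\frac{d(x,y)}{\rho(x)}\Big),
\end{equation}
the second inequality when $d(x,y)<\rho(x)$.

Theorem \ref{thm:eps} applies to each $B(x,\rho(x))$. Hence $(M,\hd)$ is locally doubling and $(s,\lambda)$-contractible, with constants depending only on $n$ and $v$. In particular, a $\delta$-separated subset of $\hB(x,r)$ has at most $C(r,\delta)$ points. We refer to these properties as \emph{bounded geometry}.

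Let $\cY$ be the class of pointed limits $(Y,\hd,h)$ of sequences $(M_i,\hd_i,h_i-h_i(x_i),x_i)$ such that
\begin{equation}\label{eq:noenergy}
\mu_i(\hB(x_i,r))\to0\quad\text{for every }r.
\end{equation}
By a diagonal argument, $\cY$ is closed under limits and under changes of base point, with $h$ renormalized. On $Y$ put $\rho=e^h$, and let $d$ be the length metric with element $\rho\,d\hat s$. Write $\bar Y$ for the $d$-completion and $\partial Y=\bar Y\setminus Y$.

In $M$ or $Y$, define $\theta(x,y)\in[0,\pi]$ by
$$\min\{d(x,y),\rho(x)+\rho(y)\}^2=\rho(x)^2+\rho(y)^2-2\rho(x)\rho(y)\cos\theta(x,y).$$
A curve from $x$ to $y$ of length at most $\rho(x)+\rho(y)-2\delta$ stays in $\{\rho\geq\delta\}$, so it has controlled Whitney length. It follows that $\theta$ passes to limits.

\begin{lemma}\label{lem:Y}
If $Y\in\cY$, then $(Y,d)$ is locally nonnegatively curved and $\rho=d(\cdot,\partial Y)$. For $r\leq\rho(y)/100$ we have $2^{-n-1}vr^n\leq\cH^n(B(y,r))\leq Cr^n$.
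\end{lemma}

\begin{proof}
The curvature and volume statements follow from Theorem \ref{thm:eps}, Proposition \ref{prop:key} and \eqref{eq:noenergy}. Closed balls about $y$ of radius less than $\rho(y)$ are $\hd$-bounded, hence compact. Thus $\rho\leq d(\cdot,\partial Y)$.

Let $y_i\to y$. The ball $B(y_i,\rho(y_i))$ has measure $\epsilon$, so by \eqref{eq:noenergy} it contains points whose Whitney distance from $y_i$ tends to infinity. Along a minimizing geodesic to such a point, $\rho$ drops to $o(\rho(y_i))$ within length $\rho(y_i)$. In the limit we obtain a curve from $y$ along which $\rho$ decreases to zero at unit speed. This gives the reverse inequality.
\end{proof}

\subsection{Rays}
For the moment let $Y$ be any incomplete, locally compact, locally nonnegatively curved length space. Put $\rho=d(\cdot,\partial Y)$ and define $\theta$ as above. A \emph{ray} is a unit speed curve $\gamma$, defined on $(0,a]$ or $(0,\infty)$, with $\rho(\gamma(t))=t$. In the second case we call it \emph{complete}. Rays are shortest paths. Closed balls about $x$ of radius less than $\rho(x)$ are compact. Hence every point is the end of a ray, and $x,y$ are joined by a shortest path whenever $\theta(x,y)<\pi$.

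\begin{lemma}\label{lem:mono}
The function $\rho(\alpha(t))^2-t^2$ is concave along every unit speed shortest path $\alpha$. For every ray $\gamma$ and point $y$, the function $\theta(\gamma(s),y)$ is nonincreasing in $s$.
\end{lemma}

\begin{proof}
Let $\alpha$ start at $\gamma(s)$ and make angle $\vartheta$ with the backward direction of $\gamma$. Use $\rho\leq\delta+d(\gamma(\delta),\cdot)$, apply (A1), and let $\delta\to0$. This gives
$$\rho(\alpha(t))^2\leq s^2-2st\cos\vartheta+t^2+o(t^2).$$
Adjacent angles sum to $\pi$, so this is a two-sided barrier at each interior point of a shortest path. Concavity follows, and with it the same inequality without the error term.

Suppose $0<l(s)=d(\gamma(s),y)<s+\rho(y)$, and let $\alpha$ end at $y$. By first variation, the upper right derivative of $l$ is at most $\cos\vartheta$. Hence $s(l^2)'\leq s^2+l^2-\rho(y)^2$, which says that $(s^2+\rho(y)^2-l^2)/s$ is nondecreasing. So the continuous function $\theta(\gamma(s),y)$ is locally nonincreasing wherever it is less than $\pi$, and the lemma follows.
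\end{proof}

\subsection{Simple limits}
Call $Y\in\cY$ \emph{simple} if $\partial Y$ is a single point $o$ and $\bar Y$ is noncompact and nonnegatively curved. Then $\rho=d(o,\cdot)$. Lemma \ref{lem:Y} and the Bishop--Gromov inequality give $\bar Y\in\cX$.

\begin{lemma}\label{lem:D}
There is $D=D(n,v)\geq2$ such that $\hd(x,y)\leq|h(x)-h(y)|+D-1$ in every simple space.
\end{lemma}

\begin{proof}
Moving along a ray and scaling, we may assume $\rho(x)=\rho(y)=1$. A sequence of counterexamples converges to some $(X,o,x,y)$ with $X\in\cX$. Since $\dim X\geq2$, a rectifiable path joins $x$ to $y$ in $X\setminus\{o\}$. Approximating paths have bounded Whitney length, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cone}
Suppose $Y\in\cY$ is covered by a family $\Sigma$ of complete rays, and that for $\gamma,\sigma\in\Sigma$ the number $\min\{\theta(\gamma(s),\sigma(t)),\pi/2\}$ is independent of $s$ and $t$. Then $\bar Y$ is the Euclidean cone over a space of curvature $\geq1$, with vertex $\partial Y$. In particular $Y$ is simple.
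\end{lemma}

\begin{proof}
Denote the number by $|\gamma\sigma|$. Distinct rays of $\Sigma$ are disjoint, and when $|\gamma\sigma|<\pi/2$ the distances between their points obey the Euclidean law of cosines. Placing two planar sectors side by side shows that $|\gamma\sigma|$ satisfies the triangle inequality. It also shows that equality holds when the middle ray meets a shortest path between nearby points of the other two. So this metric agrees locally with its induced length metric. The resulting space $\Sigma\cong\{\rho=1\}$ is connected and complete, and $Y$ is isometric to the punctured cone over it. By \cite[Theorem 4.7.1]{BBI}, $\Sigma$ has curvature $\geq1$. Since $\dim\Sigma=n-1\geq2$, its diameter is at most $\pi$, and the whole cone is nonnegatively curved.
\end{proof}

\section{Necks}\label{sec:necks}

\subsection{Chains and tubes}
Put $R=10D$. Call $x\in M$ a \emph{neck point} if $h-h(x)$ takes both values $\pm2$ on $\hB(x,R)$, and
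\begin{equation}\label{eq:neck}
\hd(y,y')\leq|h(y)-h(y')|+D\quad\text{for all }y,y'\in\hB(x,R).
\end{equation}
By Lemma \ref{lem:D}, if $(M_i,x_i)$ converges to a simple space, then $x_i$ is a neck point for large $i$.

Let $W$ be a maximal $1$-separated subset, for $\hd$, of the points which are not neck points. It is nonempty, because $h$ has a minimum. Let $V$ be a maximal set of neck points with integer values of $h$ such that distinct points on the same level are more than $D$ apart. Then $V$ is $1$-separated and has the following properties.
\begin{enumerate}
\item[(V1)] Inequality \eqref{eq:neck} holds for every $x\in V$.
\item[(V2)] The values of $h$ on $V$ differ by integers. Distinct points of $V$ on the same level are at least $R$ apart.
\item[(V3)] If $\hd(y,W)>R$ and $t\in\{-1,0,1\}$, there is $x\in V$ with $\hd(x,y)\leq D+2$ and $|h(x)-h(y)-t|\leq1/2$.
\end{enumerate}
To see (V3), note that $y$ is a neck point, so there is a point $y'$ on a suitable integer level within $D+2$ of $y$. It too is a neck point, so it is within $D$ of some $x\in V$ on that level. Now apply \eqref{eq:neck} at $y$. All three properties pass to pointed limits, and the next definitions apply to such limits as well.

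Two points of $V$ are \emph{consecutive} if their levels differ by one and their distance is less than $R$. The distance is then at most $D+1$, so this relation is stable under convergence. By (V2), each point has at most one successor and one predecessor. Thus $V$ splits into maximal \emph{chains} $(x_j)$, which we index by their levels. By (V3), the first and last points of a chain, when they exist, are within $R$ of $W$.

For $x\in V$ put
$$A_x=\{y\in\hB(x,R):|h(y)-h(x)|<1\}\subset\hB(x,D+1).$$
The \emph{tube} of a chain is the open set $T=\bigcup_jA_{x_j}$, and we write $T(a,b)=T\cap\{a<h<b\}$. If $A_x$ meets $A_{x'}$, then $x$ and $x'$ are equal or consecutive. So different tubes are disjoint, and by (V3) they cover $\{\hd(\cdot,W)>R\}$. If $a<b$ are levels of the chain, then $T\cap\{a\leq h\leq b\}$ is compact. Indeed, a limit point of $A_{x_j}$ on level $j\pm1$ lies in $A_{x_{j\pm1}}$ whenever $x_{j\pm1}$ exists. Hence a curve can leave $T(a,b)$ only through the levels $a$ and $b$.

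Suppose a chain in $Y\in\cY$ is infinite downward. Then $T(-\infty,j)$ has $d$-diameter at most $Ce^j$. So $x_j$ converges, as $j\to-\infty$, to an isolated point $o$ of $\partial Y$, and the sets $T(-\infty,j)\cup\{o\}$ are relatively compact neighborhoods of $o$ in $\bar Y$. We call $o$ a \emph{puncture}.

\begin{lemma}\label{lem:remove}
The space $\bar Y$ is locally nonnegatively curved near each puncture. If $Y$ contains a chain which is infinite in both directions, then $Y$ is simple.
\end{lemma}

\begin{proof}
In the second statement the tube is open and closed, so it is all of $Y$ and $\partial Y$ is one puncture. It therefore suffices to prove the first statement.

For rays $\gamma,\sigma$ starting at $o$, Lemma \ref{lem:mono} shows that $\theta(\gamma(s),\sigma(t))$ increases to a limit $\theta_0(\gamma,\sigma)$ as $s,t\to0$. By (V1) and bounded geometry, for each $\delta>0$ there is a finite family of rays which is $\delta$-dense for $\theta_0$. Let $Z\in\cY$ be a limit of $(Y,x_j)$ as $j\to-\infty$. The rays of the families for $\delta=1,\frac12,\frac13,\dots$ converge to complete rays, along any two of which $\theta$ is constant. By monotonicity their union is dense in $Z$. After taking further limits, Lemma \ref{lem:cone} shows that $Z$ is a punctured cone over a space of curvature $\geq1$. In such a space a point has at most one antipode. We may include any three given rays in the families, so
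$$\theta_0(\gamma,\sigma_1)=\theta_0(\gamma,\sigma_2)=\pi\quad\text{implies}\quad\theta_0(\sigma_1,\sigma_2)=0.$$
By monotonicity, $\sigma_1$ and $\sigma_2$ then agree on their common domain.

We now work in a small neighborhood of $o$, where $\rho=d(o,\cdot)$ and shortest paths of $\bar Y$ exist. For $p\neq o$, we have shown that the set
$$S_p=\{y:d(p,y)=d(p,o)+d(o,y)\}$$
is $\{o\}$ or an initial arc of a single ray. Let $\alpha$ be a shortest path which misses $o$. We claim that $d(p,\alpha(t))^2-t^2$ is concave. Where $\alpha(t)\notin S_p$, shortest paths from $p$ miss $o$ and (A1) applies. Suppose $\alpha(t_0)\in S_p$. By nonbranching, on each side of $t_0$ the path $\alpha$ either follows $S_p$ for a while or leaves it at once. In both cases the function is concave on that side. It has no convex corner at $t_0$, because $d(p,\cdot)$ is touched from above there by the semiconcave function $d(p,o)+\rho$. This proves the claim.

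Now take $z\neq o$ and $y_1,y_2,y_3\notin S_z$. Shortest paths from $z$ to the $y_k$ miss $o$. By the claim, comparison angles at $z$ are monotone along them, so they are at most the actual angles. These sum to at most $2\pi$. Thus \eqref{eq:quad} holds for a dense set of quadruples, and hence for all.
\end{proof}

\subsection{The size of the complement}
The main estimate is the following.

\begin{theorem}\label{thm:count}
$|W|\leq C\mu(M)$.
\end{theorem}

For open manifolds we do not yet know that $W$ is finite, so we first bound its growth. The function $\nu(t)=|W\cap\{h\leq t\}|$ is finite because $h$ is proper.

\begin{lemma}\label{lem:growth}
The function $\nu$ grows subexponentially.
\end{lemma}

\begin{proof}
We may assume $M$ is open. Since $\mu$ is finite, every sequence of points tending to infinity satisfies \eqref{eq:noenergy}. Let $a(t)$ be the largest size of a $1$-separated subset of $\{h=t\}$, and fix $k\geq1$. For $x$ on level $t+k$ let $x'$ be a nearest point on level $t$. Limit spaces are covered by rays, so $\hd(x,x')\to k$ uniformly as $t\to\infty$, and in any limit $x'$ and $x$ lie on one ray. For large $t$, Lemma \ref{lem:mono} and \eqref{eq:whit} therefore show that $\hd(x,y)\geq1$ implies $\hd(x',y')\geq1/4$. Hence $a(t+k)\leq Ca(t)$ for large $t$, with $C$ independent of $k$. So $a$ grows subexponentially. For large $t$, each point of $\{t\leq h\leq t+1\}$ is within distance $2$ of level $t$, so $\nu(t+1)-\nu(t)\leq Ca(t)$.
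\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Suppose there are $(M_i,\mu_i)$ with $|W_i|\geq i\mu_i(M_i)$. By Lemma \ref{lem:growth} we can choose $t_i$ with
\begin{equation}\label{eq:folner}
\nu_i(t_i)\geq i\mu_i(M_i),\qquad\nu_i(t_i+i)\leq(1+1/i)\,\nu_i(t_i-i).
\end{equation}
If $W_i$ is finite, any large $t_i$ will do.

\emph{Step 1: a random limit.} Choose a root $z$ uniformly from $W_i\cap\{h\leq t_i\}$. By bounded geometry, the objects $(M_i,\hd,h-h(z),W_i,V_i,z)$ lie in a compact metrizable space for the pointed Gromov--Hausdorff topology. So their laws converge weakly to the law of a random object $(Y,\hd,h,W,V,z)$. The mean of $\mu_i(\hB(z,r))$ is at most $C(r)/i$. Hence almost every $Y$ is a limit of rooted manifolds satisfying \eqref{eq:noenergy}. The roots are not neck points, so
\begin{equation}\label{eq:notsimple}
\text{almost surely $Y\in\cY$ and $Y$ is not simple.}
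\end{equation}
In particular, by Lemma \ref{lem:remove}, no chain of $Y$ is infinite in both directions.

The limit satisfies the mass transport principle
\begin{equation}\label{eq:mtp}
\mathbb E\sum_{w\in W}F(z,w)=\mathbb E\sum_{w\in W}F(w,z)
\end{equation}
for every Borel function $F\geq0$ of the doubly rooted object, with $h$ taken up to an additive constant. Indeed, let $F$ be continuous and vanish for $\hd(z,w)>r$. In $M_i$ the two sides differ only by pairs on opposite sides of level $t_i$, which are negligible by \eqref{eq:folner}. Both sums are bounded continuous functions of the rooted object, so \eqref{eq:mtp} holds for such $F$. Its two sides are thus the same Radon measure.

Let $\{\chi_w\}_{w\in W}$ be the partition of unity with $\chi_w(x)$ proportional to $(\hd(x,W)+1-\hd(x,w))_+$. Call a measure \emph{canonical} if it is assigned to $(Y,\hd,h,W,V)$ measurably and without reference to the root. The \emph{intensity} of a canonical measure $\lambda$ on $Y$ is $I(\lambda)=\mathbb E\int\chi_z\,d\lambda$. We use two consequences of \eqref{eq:mtp}.
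\begin{enumerate}
\item[(I1)] The two marginals of a canonical measure $\Pi$ on $Y\times Y$ have the same intensity.
\item[(I2)] If $I(\lambda)=0$, then $\lambda=0$ almost surely.
\end{enumerate}
They follow by taking $F(z,w)=\int\chi_z\otimes\chi_w\,d\Pi$ and $F(z,w)=\int\chi_w\,d\lambda$, respectively.

\emph{Step 2: there are no infinite chains.} Let $p^\uparrow$ be the intensity of the counting measure on the first points of upward infinite chains. Define $p^\downarrow$ in the same way using the last points of downward infinite chains. Both are finite, since these points are within $R$ of $W$.

In $M_i$ every chain has a first point. So among the chains with at least $\ell$ points, there are no more last points than first points below any given level. Being such an end point is a local condition which is stable under convergence. Using \eqref{eq:folner} and letting $i\to\infty$, and then $\ell\to\infty$, we obtain
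\begin{equation}\label{eq:balance}
p^\downarrow\leq p^\uparrow.
\end{equation}

Let $Y'$ be $Y$ together with all its punctures. It is locally compact and, by Lemma \ref{lem:remove}, locally nonnegatively curved. For an upward infinite chain $e=(x_j)_{j\geq a}$ put $U_e=T(a,\infty)$. These sets are open, unbounded and pairwise disjoint. Each has compact boundary, and $d$-bounded closed subsets of its closure are compact.

We claim that almost surely, if there is such a chain, then $Y'$ is complete. Suppose $Y'$ is incomplete, and let $\rho'\geq\rho$ be the distance to $\partial Y'$. A $\rho'$-ray ending at $x_j\in U_e$ must cross the compact set $\partial U_e$. Letting $j\to\infty$, we obtain a complete $\rho'$-ray which eventually lies in $U_e$. Let $P_e$ be the set of points of $Y$ on such rays. These sets have two properties.

First, $P_e$ comes within Whitney distance $R$ of infinitely many points of $W$. Otherwise, since $\rho\to0$ at the start of a $\rho'$-ray, an initial arc of one of its rays would avoid the $R$-neighborhood of $W$. The arc would then lie in a single tube, with its puncture added if it has one. The chain of that tube would be infinite downward, and the ray would start at its puncture. But the ray starts on $\partial Y'$.

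Second, $\hd(P_e,P_{e'})\geq\log2$ for $e\neq e'$. Indeed, rays $\gamma,\sigma$ ending up in $U_e,U_{e'}$ satisfy $d(\gamma(t),\sigma(t))\geq2t-O(1)$, because a path between them crosses $\partial U_e$. So their angle $\theta$, computed with $\rho'$, tends to $\pi$. By Lemma \ref{lem:mono} it is identically $\pi$. Thus $d(x,y)\geq\rho'(x)\geq\rho(x)$ for $x\in P_e$ and $y\in P_{e'}$, and \eqref{eq:whit} applies.

On the event that $Y'$ is incomplete, send unit mass from the first point of $e$ to every $w\in W$ with $\hd(w,P_e)\leq R$. Each first point sends infinite mass, while each $w$ receives at most $C$ by bounded geometry. The claim follows from (I1) and (I2).

Now suppose $Y'$ is complete and has an upward infinite chain. Then $Y'$ is nonnegatively curved, and by Lemma \ref{lem:Y} it contains arbitrarily large balls of volume at least $r^n/C$. By the splitting theorem it has one end, so there is exactly one such chain. The set $\partial Y$ is nonempty and consists of punctures. By \eqref{eq:notsimple} there are at least two of them. Send unit mass from the last point of each downward infinite chain to the first point of the upward one. Then (I1) gives $p^\downarrow\geq2p^\uparrow$. With \eqref{eq:balance}, both intensities vanish. By (I2), almost surely all chains are finite.

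\emph{Step 3: the limit is a cone.} Put $\hat m=\rho^{-n}\cH^n$. Let $\mathcal D$ be the closed set of points $\gamma(t)$, where $\gamma$ is a ray defined on $(0,2t]$. Define $\Phi:\mathcal D\to Y$ by $\Phi(\gamma(t))=\gamma(2t)$. By Lemma \ref{lem:mono}, $\Phi$ is well defined and locally $2$-Lipschitz. It is onto and doubles $\rho$, so $\hat m(\Phi(A))\leq\hat m(A)$ for $A\subset\mathcal D$.

For an integer $r\geq R+1$ let $N=\{\hd(\cdot,W)\leq r\}$. Then $I(\hat m|_N)<\infty$. Let $\Phi_N:\mathcal D_N\to N$ be the first return map of $\Phi$, defined at the points of $N$ whose orbit exists until it returns to $N$. Every ray comes within $R$ of $W$ at arbitrarily small parameters, since otherwise it would start in the tube of an infinite chain. Hence $\Phi_N$ is onto. Decomposing its domain by return time, we get
$$(\Phi_N)_*(\hat m|_{\mathcal D_N})\geq\hat m|_N.$$
By (I1), the left side has intensity $I(\hat m|_{\mathcal D_N})\leq I(\hat m|_N)$. So by (I2), almost surely $\mathcal D_N$ has full measure in $N$ and $\Phi_N$ preserves $\hat m|_N$. Letting $r\to\infty$, we find that $\mathcal D=Y$ and that $\Phi$ preserves $\hat m$. In particular, complete rays cover $Y$.

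Consider the bounded continuous functions
$$G(x,y)=\big(\tfrac\pi2-\theta(x,y)\big)_+\big(1-|h(x)-h(y)|\big)_+,\qquad u(x)=\int G(x,y)\,d\hat m(y).$$
Lemma \ref{lem:mono} gives $G(\Phi x,\Phi y)\geq G(x,y)$. Since $\Phi$ preserves $\hat m$, it follows that $u\leq u\circ\Phi\leq u\circ\Phi_N$. By (I1), the measures $u\,\hat m|_N$ and $(u\circ\Phi_N)\hat m|_N$ have the same finite intensity. Hence almost surely $u\circ\Phi=u$, and by continuity $G(\Phi x,\Phi y)=G(x,y)$ for all $x,y$.

For complete rays $\gamma,\sigma$, the number $\min\{\theta(\gamma(2^k),\sigma(2^k)),\pi/2\}$ is therefore independent of $k\in\mathbb Z$. By monotonicity, the hypothesis of Lemma \ref{lem:cone} holds. So $Y$ is simple, contradicting \eqref{eq:notsimple}.
\end{proof}

\section{Topological estimates using integral curvature bounds}\label{sec:top}

It remains to turn Theorem \ref{thm:count} into a bound on topology. Sets of bounded Whitney size are handled by the usual nerve argument.

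\begin{lemma}\label{lem:nerve}
Let $A\subset M$ be an open set covered by $k$ Whitney unit balls. The inclusion of $A$ into its Whitney $\frac13$-neighborhood factors up to homotopy through a simplicial complex with at most $Ck$ simplices.
\end{lemma}

\begin{proof}
Cover $A$ by the $\delta$-balls about a maximal $\delta$-separated subset, and map $A$ to the nerve by a partition of unity. The nerve has at most $C(\delta)k$ simplices, and its dimension is bounded independently of $\delta$. For small $\delta=\delta(n,v)$, local contractibility gives a map from the nerve to $M$ which sends vertices to centers and simplices to sets of diameter at most $C\delta$. The composite moves points by at most $C\delta$. So it is homotopic to the inclusion with tracks of diameter less than $1/3$.
\end{proof}

Tubes may be arbitrarily long, but we can push them down one level at a time.

\begin{lemma}\label{lem:push}
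There is an integer $\ell=\ell(n,v)$ with the following property. Suppose a chain in $M$ contains $x_{j-\ell},\dots,x_{j+\ell}$ and $\mu(\hB(x_j,\ell))\leq1/\ell$. Then the inclusion $T(j-\ell,j+1)\to M$ is homotopic, relative to $T(j-\ell,j-\ell+1)$, to a map into $T(j-\ell,j)$.
\end{lemma}

\begin{proof}
Take counterexamples with $\ell\to\infty$, based at $x_j$ and rescaled so that $j=0$. The limit $Y\in\cY$ has a chain which is infinite in both directions, so it is simple by Lemma \ref{lem:remove}. By Lemma \ref{lem:retract} there is a homotopy $H_t$ from the identity of $Y$ to a map into $\{h<-1\}$, which is stationary on $\{h<-c\}$ for some $c\geq1$.

Apply Lemma \ref{lem:transfer} for the Whitney metrics. On $T(-c-3,1)$, follow the short homotopy from the inclusion to $\psi_i\phi_i$ by $\psi_iH_t\phi_i$. Points with $h\leq-c-1$ have tracks of diameter $o(1)$. Multiply the time parameter by a cutoff which is $0$ for $h\leq-c-2$ and $1$ for $h\geq-c-1$, and extend by the inclusion to $T(-\ell,1)$. The final map takes values in $\{h<0\}$. The points which move stay within a bounded distance of $x_0$, and $\hB(x_0,\ell)\subset T(-\ell,\ell)$. So for large $\ell$ this is a homotopy of the required kind, a contradiction.
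\end{proof}

\begin{theorem}\label{thm:general}
If a complete connected $n$-manifold $M$ carries an admissible measure $\mu$, then $c(M)\leq1+C\mu(M)$.
\end{theorem}

\begin{proof}
If $\mu(M)\leq\epsilon$, then every ball is contractible in $M$ by Theorem \ref{thm:eps}, so $M$ is contractible. Assume $\mu(M)>\epsilon$.

Call a point of $V$ \emph{good} if it satisfies the hypothesis of Lemma \ref{lem:push}, and \emph{bad} otherwise. Each chain begins within $R$ of $W$, so there are at most $C|W|$ chains. Each has at most $2\ell$ points too close to one of its ends. By bounded overlap, at most $C\mu(M)$ points of $V$ fail the condition on $\mu$. By Theorem \ref{thm:count}, there are thus at most $C\mu(M)$ bad points.

Let $Q$ be the open Whitney $(R+1)$-neighborhood of $W$ and the bad points, and let $Q^+$ be the $\frac13$-neighborhood of $Q$. Put
$$P=\bigcup_{x\text{ good}}\big\{y\in A_x:|h(y)-h(x)|<\tfrac23\big\},\qquad P^+=\bigcup_{x\text{ good}}A_x.$$
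By (V3), $M=P\cup Q$. The set $P^+$ contains the $\frac13$-neighborhood of $P$. By Lemma \ref{lem:nerve}, the inclusions $P\cap Q\to P^+\cap Q^+$ and $Q^+\to M$ factor up to homotopy through complexes $K_0$ and $K_1$ with at most $C\mu(M)$ simplices.

The same holds for $P^+\to M$. Indeed, $P^+$ is the disjoint union of the open sets $T(a-1,b+1)$, one for each maximal run $x_a,\dots,x_b$ of good points, where $b\leq\infty$. Apply Lemma \ref{lem:push} successively for $j=b,b-1,\dots,a$, keeping the lower part of the tube fixed each time. If $b=\infty$, perform the $j$th homotopy during the time interval $[2^{a-j-1},2^{a-j}]$. This is continuous at time zero, because points with $h<t$ are not moved when $j\geq t+\ell$. The final map lands in $T(a-\ell,a)$, which is within a bounded distance of the bad point $x_{a-1}$. So Lemma \ref{lem:nerve} factors $P^+\to M$ up to homotopy through a complex $K_2$ with at most $C\mu(M)$ simplices.

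A partition of unity factors the identity of $M$ through the double mapping cylinder of $Q^+\leftarrow P\cap Q\to P^+$. Since the homotopy through $K_0$ takes place in $P^+\cap Q^+$, we can use it on both sides. Hence the identity factors up to homotopy through the double mapping cylinder of $Q^+\leftarrow K_0\to P^+$. Now deform the map from this space to $M$, by homotopy extension, so that on the two ends it factors through $K_1$ and $K_2$. It then factors through a double mapping cylinder
$$K_1\cup(K_0\times[0,1])\cup K_2.$$
After cellular approximation of the attaching maps, this is a CW complex with at most $C\mu(M)$ cells which dominates $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $E(M)<\infty$. Apply Theorem \ref{thm:general} to $\mu=(\kappa^{n/2}+a)\vol$, with $a=1/\vol M$, $a=1/(vr_0^n)$ and $a=0$ in the three cases. In the first two cases $\mu(B(x,r))<1$ forces $r\leq\diam M$ and $r\leq r_0$, respectively. So $\mu$ is admissible. In the second case the additive constant is absorbed, because $\vol M\geq vr_0^n$.
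\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
The homology and fundamental group of $M$ are retracts of those of a dominating complex. A retract of a finitely presented group is presented by adding one relation for each generator. By Poincar\'e duality, the number of ends is at most $1+b_{n-1}(M;\mathbb Z_2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
By Theorem \ref{thm:eps}, these manifolds are $(\tau r_0,3L)$-contractible. For $r\leq r_0$ they are covered by at most $2^n\Lambda/(vr^n)$ balls of radius $r$. A class of closed $n$-manifolds with these two properties has finitely many homotopy types \cite{P}, and finitely many homeomorphism types when $n\geq4$ \cite{GPW,Fe}.
\end{proof}

\end{document}
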